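\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]

\newcommand{\h}{\mathfrak{h}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\rank}{\operatorname{rank}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}
\title{Square summable perturbations of Schr\"odinger operators with infinitely many channels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every real potential $V\in\ell^2(\mathbb{Z}^d)$, $d\geq 2$, the absolutely
continuous part of the discrete Schr\"odinger operator is unitarily equivalent to the discrete
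Laplacian. We also prove that bounded square integrable potentials preserve the absolutely continuous
spectrum of $-\Delta+V_0$ on $\mathbb{R}^d$ for an arbitrary bounded background $V_0$ that is
independent of one variable. Both results follow from an extension of the Deift--Killip theorem to
Hilbert--Schmidt operator-valued potentials, in which the transversal operator may have any spectrum
that is bounded below. The proof is a sum rule for the transmission determinant of the fastest
channels, averaged over the threshold at which the channels are cut off.
\end{abstract}

\section{Introduction}

Which perturbations leave the absolutely continuous spectrum of an operator intact is one of the
oldest questions of scattering theory. For abstract perturbations the answer is classical. Trace
class perturbations do, whereas by the Weyl--von Neumann theorem an arbitrarily small
Hilbert--Schmidt perturbation can make the spectrum pure point. Potentials behave better.
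Deift and Killip \cite{DK} proved that on the line every square integrable potential preserves the
absolutely continuous spectrum, and the exponent $2$ cannot be increased \cite{KLS}. Their theorem
was extended to periodic backgrounds by Killip \cite{Ki} and to finite systems by Molchanov and
Vainberg \cite{MV}, and it was sharpened to an exact sum rule by Killip and Simon \cite{KS}.
A theorem of Denisov \cite{De1} allows further channels to be attached to such a system by a
Hilbert--Schmidt coupling, provided that their essential spectrum avoids the energies under
consideration; see also \cite{FHS}.

In this paper we study systems with infinitely many channels, whose thresholds may fill intervals.
This is what one obtains by separating one variable in a problem in higher dimensions. Let $A$ be a
self-adjoint operator on a separable Hilbert space $\h$ that is bounded from below. In the
\emph{continuous model} we put $X=\mathbb{R}$ and
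\begin{equation}\label{cont}
 H_0=-\partial_x^2+A,\qquad \theta(\lambda)=\lambda .
\end{equation}
In the \emph{discrete model} we assume $A\leq0$, and we put $X=\mathbb{Z}$ and
\begin{equation}\label{disc}
 (H_0\psi)(x)=A\big(\psi(x+1)+\psi(x-1)\big),\qquad \theta(\lambda)=-|\lambda|/2 .
\end{equation}
In both cases $H_0$ acts in $L^2(X;\h)$, and integrals over $\mathbb{Z}$ are sums. The number of
channels that are open at the energy $\lambda$ is
\[
 n(\lambda)=\rank\one_{(-\infty,\theta(\lambda))}(A)\in\{0,1,2,\dots,\infty\}.
\]
We perturb $H_0$ by a strongly measurable, uniformly bounded family of self-adjoint operators $V(x)$
on $\h$ such that
\begin{equation}\label{hyp}
 \int_X\big\|V(x)\one_{(-\infty,\Lambda)}(A)\big\|_{\HS}^2\,dx<\infty
 \qquad\text{for every }\Lambda\in\mathbb{R}.
\end{equation}
For ordinary potentials, (\ref{hyp}) follows from square integrability in all the variables.

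Slowly decaying potentials in higher dimensions have been considered by many authors. Simon \cite{Si}
conjectured that $\int V^2|x|^{1-d}dx<\infty$ suffices to preserve the absolutely continuous spectrum
of the Laplacian on $\mathbb{R}^d$. This was recently disproved by Becker and Yang \cite{BY}, so the
Deift--Killip theorem does not carry over in that form. The positive results are mainly of two kinds.
The first kind rests on resolvent estimates. On $\mathbb{R}^d$ these reach the Stein--Tomas class
$L^{(d+1)/2}$ \cite{IS}. On $\mathbb{Z}^d$ they are further limited by the degeneracies of the Fermi
surfaces; see \cite{KM}, and \cite{TT}, which treats $\ell^{d/3}$ for $d\geq4$ and thus includes
$\ell^2$ when $d\geq 6$. The second kind rests on trace formulas for the spherically symmetric
channel. In this way Laptev, Naboko and Safronov \cite{LNS} treated oscillating potentials in
dimensions $d\geq3$, and Safronov \cite{Sa} treated potentials in $L^{d+1}$ whose Fourier transform is
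square integrable near the origin. Both methods use the explicit form of the free operator. For
operator-valued potentials with $A=0$ and $\|V(\cdot)\|\in L^2\cap L^\infty$, Denisov \cite{De2}
obtained absolutely continuous spectrum for almost every coupling constant. To our knowledge it has
remained open whether all $\ell^2$ potentials preserve the absolutely continuous spectrum on
$\mathbb{Z}^2$ or $\mathbb{Z}^3$, and whether the Deift--Killip theorem holds over a general
transversal operator. We answer both questions in the affirmative.

The obstacle is that no gap separates any group of channels from the others. At a complex energy,
however, each channel decays at a definite rate, and in both models these rates are ordered in the same
way as the thresholds, whatever the energy. We therefore consider the determinant of the transmission
matrix of the channels with thresholds below a level $q$. It is holomorphic in the energy, and it is
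bounded by a product of norms of exterior powers. For an individual $q$ the error in this bound need
not be small. Its average over $q$, on the other hand, is controlled by a squared Hilbert--Schmidt norm,
uniformly in the number of channels.

Several ingredients are borrowed. Applying one-dimensional trace formulas to operator-valued potentials
is an idea of Laptev and Weidl \cite{LW} and of \cite{LNS}. The localization of a sum rule in energy by
means of harmonic measure on a flat triangle follows \cite{Ki,De1}, and the passage from compactly
supported potentials to general ones follows \cite{DK,KS}. Estimating the growth of volumes by sums of
leading eigenvalues is standard in the theory of Lyapunov exponents \cite{CFT}. The averaging identity
is the matrix case of Koplienko's trace formula \cite{Ko}.

The plan of the paper is the following. Section 2 contains the estimates for the model operators and
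for the propagation of decaying solutions. In Section 3 we prove a sum rule for finite systems whose
constants do not depend on the number of channels. In Section 4 we pass to the limit and obtain our
main result.

\begin{theorem}\label{main}
Let $H_0$ be given by (\ref{cont}) or (\ref{disc}), and let $V$ satisfy (\ref{hyp}). Then for almost
every $\lambda\in\mathbb{R}$ the absolutely continuous spectrum of $H=H_0+V$ has multiplicity at least
$n(\lambda)$ at $\lambda$.
\end{theorem}

The discrete Laplacian takes the form (\ref{disc}) when the lattice is cut into layers orthogonal to
the main diagonal. This leads to our second theorem, which covers the whole band.

\begin{theorem}\label{lattice}
Let $d\geq2$, let $(H_0\psi)(m)=-\sum_{|m'-m|=1}\psi(m')$ on $\ell^2(\mathbb{Z}^d)$, and let
$V\in\ell^2(\mathbb{Z}^d)$ be real. Then the absolutely continuous spectrum of $H_0+V$ is essentially
supported by $[-2d,2d]$ and has infinite multiplicity almost everywhere on this interval. In particular,
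the absolutely continuous part of $H_0+V$ is unitarily equivalent to $H_0$.
\end{theorem}

The continuous model gives the third theorem. In it, $Y$ is a complete Riemannian manifold whose heat
kernel at time one is bounded on the diagonal, for instance $\mathbb{R}^{d-1}$ or any manifold of
bounded geometry.

\begin{theorem}\label{product}
Let $V_0\in L^\infty(Y)$ and $V\in L^2(\mathbb{R}\times Y)\cap L^\infty(\mathbb{R}\times Y)$ be real,
and put $A=-\Delta_Y+V_0$. Then the absolutely continuous spectrum of
\[
 -\Delta_{\mathbb{R}\times Y}+V_0+V
\]
is essentially supported by $[\inf\sigma(A),\infty)$. It has infinite multiplicity at almost every
energy above $\inf\sigma_{\mathrm{ess}}(A)$.
\end{theorem}

For $Y=\mathbb{R}^{d-1}$, $d\geq3$ and $V_0=0$ the preservation of the spectrum is known from
\cite{IS,Sa}. The point of Theorem \ref{product} is that $V_0$ is arbitrary, so that $A$ may have
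spectrum of any type. The exponent $2$ is optimal in Theorems \ref{main} and \ref{product}. Indeed, let
$Y$ be compact, and let $V=V(x)$ be a sparse potential as in \cite{KLS} that belongs to $L^p$ for all
$p>2$ and produces no absolutely continuous spectrum on the line. Then the operator on
$\mathbb{R}\times Y$ has none either.

\section{Separation of variables and the model operators}

Throughout Sections 2 and 3 we fix a compact interval $I$ of length at most one, a number $K\geq0$, and
numbers
\[
 a_-<q_0<q_1<\min_{\lambda\in I}\theta(\lambda).
\]
The letters $c$ and $C$ denote positive constants that depend only on these data. Let $\T$ be the open
isosceles triangle in the upper half plane with base $I$ and base angles $\pi/12$. Let $z_0$ be its
centroid and $\omega$ the harmonic measure of $\T$ at $z_0$. Unless stated otherwise,
$z\in\overline{\T}\setminus I$ and $y=\Im z$. Thus $\Re z\in I$ and $0<y<1$. We write $\|\cdot\|_1$ for
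the trace norm, and inner products are linear in the second argument.

\subsection{The channels}

In the continuous model we set $\Lambda=\max I+K+1$, and in the discrete model $\Lambda=0$. For
$a_-\leq a<\Lambda$ we define $\kappa=\kappa(a,z)$, with $\Im\kappa>0$, and $w=w(a,z)$ by
\[
\begin{array}{lll}
 \kappa^2=z-a, & w=\kappa & \text{in the continuous model},\\[2pt]
 2a\cos\kappa=z,\quad 0<\Re\kappa<\pi,\quad & w=-a\sin\kappa\quad & \text{in the discrete model}.
\end{array}
\]
If $\h=\mathbb{C}$ and $A=a$, then in both models the resolvent of $H_0$ has the kernel
\begin{equation}\label{free}
 \frac{i}{2w}\,e^{i\kappa|x-x'|}.
\end{equation}

\begin{lemma}\label{channels}
For $a_-\leq a<\Lambda$ we have $\Im\kappa\geq cy$ and $|w|\geq cy$, and $\Im\kappa$ is a strictly
increasing function of $a$. If $a\leq q_1$, then $\kappa$ and $w$ extend holomorphically to a
neighborhood of $\overline\T$ and are real on $I$. In this case the function
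$s(a,z)=e^{-2\Im\kappa(a,z)}$ and the function $w$ satisfy
\[
 c\leq\Re w\leq|w|\leq C,\qquad |\Im w|\leq Cy,\qquad s\geq c,\qquad \partial_a s\leq-cy .
\]
In the continuous model we also have $s>e^{-2}$ for $a\leq q_1$.
\end{lemma}

\begin{proof}
In the continuous model,
\[
 y=2\Re\kappa\,\Im\kappa,\qquad |w|^2=|z-a|\geq y,\qquad
 \partial_a\Im\kappa=\frac{\Im\kappa}{2|w|^2}.
\]
In the discrete model $4w^2=4a^2-z^2$, so $|w|\geq y/2$, and
\[
 y=2|a|\sin(\Re\kappa)\sinh(\Im\kappa),\qquad
 \partial_a\Im\kappa=\frac{|a|\sinh(2\Im\kappa)}{2|w|^2}.
\]
This proves the first sentence. If $a\leq q_1$, then $\Re w^2\geq c$ on $\overline\T$, and
$\Re w>0$. Hence $w$ is the principal square root of $w^2$, and $\overline\T$ stays away from the branch
points of $\kappa$. The stated bounds follow from this and the formulas above. In the continuous model
$\Re(z-a)>0$ implies $(\Im\kappa)^2\leq y/2<1$, which gives the last claim.
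\end{proof}

\subsection{Finite systems}

\begin{definition}
A \emph{finite system of size $\varepsilon$}, where $0<\varepsilon\leq1$, is an operator
$H=H_0+V_h+W$ with the following properties.
\begin{enumerate}
\item The space $\h$ is finite dimensional and $A\geq a_-$. In the discrete model $A<0$.
\item The potentials $V_h$ and $W$ are bounded and self-adjoint, and they vanish for $|x|\geq L$, where
$L$ is a positive integer.
\item With $\Pi=\one_{(-\infty,\Lambda)}(A)$ we have $V_h=(1-\Pi)V_h(1-\Pi)$ and $\|V_h(x)\|\leq K$.
\item $\int_X\|W(x)\|_{\HS}^2\,dx\leq\varepsilon^2$.
\end{enumerate}
\end{definition}

In the discrete model $\Pi=1$ and $V_h=0$. The constants $c$ and $C$ will never depend on $\dim\h$,
on $L$ or on $\varepsilon$. From now on $\kappa$ and $w$ also denote the operators $\kappa(A,z)$ and
$w(A,z)$ on $\ran\Pi$.

We regard $H_b=H_0+V_h$ as the unperturbed operator. It commutes with $\Pi$. Let $R_b$ be its resolvent
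at $z$. For an integer $j\geq0$, let $R_b^j$ be the resolvent of its restriction to $x>j$ with the
Dirichlet condition at $j$. Let $\gamma_j(x)$, $x\geq j$, be the square integrable matrix solution of
$(H_b-z)\gamma_j=0$ on $x>j$ with $\gamma_j(j)=1$. We put $U_j^0=\gamma_j(j+1)$.

\begin{lemma}\label{background}
There is a constant $0<c_1\leq1$, depending only on the fixed data, such that
\[
 \|\gamma_j(x)\|\leq e^{-c_1y(x-j)},\qquad
 \|R_b(x,x')\|+\|R_b^j(x,x')\|\leq Cy^{-1}e^{-c_1y|x-x'|}.
\]
The operator $U_j^0$ commutes with $\Pi$. It equals $e^{i\kappa}$ on $\ran\Pi$ and has norm at most
$e^{-1}$ on $\ker\Pi$.
\end{lemma}

\begin{proof}
On $\ran\Pi$ we have $\gamma_j(x)=e^{i\kappa(x-j)}$, the kernel of $R_b$ is (\ref{free}), and that of
$R_b^j$ is obtained from it by odd reflection in $j$. So Lemma \ref{channels} applies.

The space $\ker\Pi$ occurs only in the continuous model, and there $\Re(A+V_h-z)\geq1$. Any solution
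$\psi$ therefore satisfies $\|\psi\|''\geq\|\psi\|$ in the sense of distributions. The maximum principle
gives $\|\gamma_j(x)\|\leq e^{-(x-j)}$ on $\ker\Pi$. For $\psi=R_b(\cdot,x')g$ or
$\psi=R_b^j(\cdot,x')g$ with $g\in\ker\Pi$, it gives $\|\psi(x)\|\leq e^{-|x-x'|}\|\psi(x')\|$.
Finally $\|\psi(x')\|\leq\|g\|$, because
\[
 \|\psi(x')\|^2\leq\int\big(\|\psi'\|^2+\|\psi\|^2\big)\,dx\leq\Re\langle\psi(x'),g\rangle .
 \qedhere
\]
\end{proof}

\subsection{Propagation of decaying solutions}

We shall also need complex coupling constants. Let $R$ and $R^j$ be the resolvents at $z$ of $H_b+tW$ on
$X$ and on $x>j$, respectively. By Lemma \ref{background}, the operators $R_b$ and $R_b^j$ map $L^2$ to
$L^\infty$ with norm at most $Cy^{-3/2}$. So there is a constant $0<c_0\leq1$ such that $tWR_b$ and
$tWR_b^j$ have norm at most $1/2$ when $z=z_0$ and $|t|\varepsilon\leq c_0$. We call the pair $(z,t)$
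\emph{admissible} if
\[
 t=1\ \text{ and }\ z\in\overline\T\setminus I,\qquad\text{or}\qquad
 z=z_0\ \text{ and }\ |t|\leq c_0/\varepsilon .
\]
For admissible pairs the resolvents exist, $\|R\|\leq2/y$, $\|R^j\|\leq2/y$ and $|t|\varepsilon\leq1$.

The unique square integrable solution of $(H_b+tW-z)\psi=0$ on $x>j$ with $\psi(j)=g$ is
$\psi=\gamma_jg-tR^jW\gamma_jg$. We define the operator $U_j$ on $\h$ by $U_jg=\psi(j+1)$. Write
$\delta_x$ for evaluation at $x$. The resolvent identity gives
\begin{equation}\label{expandU}
\begin{gathered}
 U_j=U_j^0+tU_j^{(1)}+U_j^{(2)},\\
 U_j^{(1)}=-\delta_{j+1}R_b^jW\gamma_j,\qquad
 U_j^{(2)}=t^2\,\delta_{j+1}R_b^jW\,R^j\,W\gamma_j .
\end{gathered}
\end{equation}
For $q\in(q_0,q_1)$ let $P=P_q=\one_{(-\infty,q)}(A)$, and let $\G=R(0,0)$ be the Green function at the
origin. By (\ref{free}), the function $\gamma(x)=R_b(x,0)(-2iw)P$ equals $e^{i\kappa|x|}P$. Hence
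\begin{equation}\label{expandZ}
\begin{gathered}
 \G(-2iw)P=P+Z,\qquad Z=tZ^{(1)}+Z^{(2)},\\
 Z^{(1)}=-\delta_0R_bW\gamma,\qquad Z^{(2)}=t^2\,\delta_0R_bW\,R\,W\gamma .
\end{gathered}
\end{equation}

\begin{lemma}\label{steps}
Let $v_j^2=\int_Xe^{-2c_1y|x-j|}\|W(x)\|_{\HS}^2\,dx$. Then $v_j\leq\varepsilon$ and
$\sum_jv_j^2\leq C\varepsilon^2/y$. For admissible $(z,t)$,
\[
 \|U_j-U_j^0\|_{\HS}\leq Cy^{-2}|t|v_j,\qquad \|U_j^{(2)}\|_1\leq Cy^{-2}|t|^2v_j^2,
\]
and, uniformly in $q$,
\[
 \|Z\|_{\HS}\leq Cy^{-2}|t|v_0,\qquad \|Z^{(2)}\|_1\leq Cy^{-2}|t|^2v_0^2 .
\]
\end{lemma}

\begin{proof}
The bounds for $v_j$ are immediate. We view $W\gamma_j$ as an operator from $\h$ to $L^2$, and
$\delta_{j+1}R_b^j$ as an operator from $L^2$ to $\h$. Lemma \ref{background} gives
\[
 \|W\gamma_j\|_{\HS}\leq v_j,\qquad \|\delta_{j+1}R_b^jW\|_{\HS}\leq Cy^{-1}v_j,\qquad
 \|\delta_{j+1}R_b^j\|\leq Cy^{-3/2}.
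\]
Insert these into (\ref{expandU}) and use $\|R^j\|\leq2/y$ and $|t|v_j\leq1$. The same argument applies
to (\ref{expandZ}).
\end{proof}

\section{A sum rule for finite systems}

Consider a finite system, and let $t=1$. Near any $\lambda_0\in I$, the kernel of the resolvent of $H_0$
is a meromorphic function of $\sqrt{z-\lambda_0}$, with a principal part of finite rank. The potential
$V_h+W$ has compact support. So by the meromorphic Fredholm theorem the matrices $R(x,0)$, for
$x\in\{0,\pm L\}$, are meromorphic functions of $\sqrt{z-\lambda_0}$ as well. In particular they extend
continuously to $\overline\T\setminus E$ for some finite set $E\subset I$, and they grow at most like a
power of $|z-e|^{-1}$ at each $e\in E$. We include in $E$ the energies at which a channel opens or
closes. For $\lambda\in I\setminus E$ we define on $\ran P$ the normalized spectral density
\[
 \rho(\lambda)=(2w)^{1/2}P\,\Im\G(\lambda+i0)\,P(2w)^{1/2}\geq0 .
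\]
It is the identity when $W=0$.

\begin{theorem}\label{sumrule}
There is an $\varepsilon_0>0$, depending only on the fixed data, with the following property. For every
finite system of size $\varepsilon\leq\varepsilon_0$ there is a $q\in(q_0,q_1)$ such that
\[
 \int_I\tr\big(\rho-1-\log\rho\big)\,d\omega\leq C\varepsilon^2 .
\]
\end{theorem}

We may assume that $P_{q_0}\neq0$, since this is the only case needed below; when $P=0$, all
determinants are one and all traces are zero. Let $n=\rank P$, and write $\det_P$ for determinants on
$\ran P$. We define
\[
 D_\pm(z,t)=\det{}_P\Big(P\,R(\pm L,0)\,(-2iw)\,e^{-i\kappa L}P\Big),\qquad F(z,t)=\tr PZ .
\]
For fixed $q$ these functions are holomorphic in $z\in\T$ when $t=1$, and in $t$ when $z=z_0$. We have
$D_\pm(z,0)=1$ and $F(z,0)=0$. Denote their derivatives in $t$ at $t=0$ by $\ell_\pm(z)$ and
$\ell_0(z)=\tr PZ^{(1)}$. Since $\partial_tR=-R_bWR_b$ at $t=0$, formula (\ref{free}) gives
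\[
\begin{split}
 \ell_\pm&=-\int_X\tr\Big(\frac{i}{2w}e^{i\kappa(|x|\mp x)}PW(x)\Big)dx,\\
 \ell_0&=-\int_X\tr\Big(\frac{i}{2w}e^{2i\kappa|x|}PW(x)\Big)dx .
\end{split}
\]
These quantities are not controlled by $\varepsilon$. However, the combination
\begin{equation}\label{linear}
 \ell:=\ell_++\ell_--\ell_0=-i\int_X\tr\big((2w)^{-1}PW(x)\big)\,dx
\end{equation}
is holomorphic near $\overline\T$ and purely imaginary on $I$. The sum rule comes from the subharmonic
function
\[
 u(z)=\log|D_+(z,1)D_-(z,1)|-\Re F(z,1)-\Re\ell(z).
\]
We first relate its boundary values to $\rho$.

\begin{lemma}\label{boundary}
On $I\setminus E$ we have $u\leq-\tr(\rho-1-\log\rho)$. Moreover
\begin{equation}\label{mean}
 u(z_0)\leq\int_{\partial\T}u\,d\omega .
\end{equation}
\end{lemma}

\begin{proof}
Let $\lambda\in I\setminus E$ and $\psi=R(\cdot,0)g$ at $z=\lambda+i0$. For $|x|\geq L$ the function
$\psi$ is outgoing in the open channels and decaying in the closed ones. Green's formula on $[-L,L]$
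shows that $\Im\langle g,\G g\rangle$ is the sum of the fluxes in the open channels. A unit eigenvector
$\phi$ of $A$ that belongs to an open channel contributes $w|\langle\phi,\psi(\pm L)\rangle|^2$ at the
end $\pm L$. Keeping only the channels in $\ran P$, we get
\[
 \Im\langle g,\G g\rangle\geq\sum_\pm\|w^{1/2}P\psi(\pm L)\|^2 .
\]
Put $T_\pm=(2w)^{1/2}PR(\pm L,0)P(2w)^{1/2}$. Then $|\det_PT_\pm|=|D_\pm|$, and the last inequality
says that
\[
 \rho\geq\tfrac12\big(T_+^*T_++T_-^*T_-\big).
\]
As $\log\det$ is monotone and concave on non-negative matrices, $\log\det_P\rho\geq\log|D_+D_-|$. Also
$\Re F=\tr\rho-n$ and $\Re\ell=0$ on $I\setminus E$. This proves the first claim.

For (\ref{mean}) we check the hypothesis of Lemma \ref{triangle}. Here we allow constants $C'$ that
depend on the system. The function $\log|D_+D_-|$ is at most $C'+C'\sum_{e\in E}\log|z-e|^{-1}$, and
$\ell$ is bounded. In an orthonormal basis of $\ran P$ consisting of eigenvectors of $A$,
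\[
 \Re F+n=2\sum_k\big(\Re w_k\,\Im\G_{kk}+\Im w_k\,\Re\G_{kk}\big).
\]
We have $\Im\G_{kk}\geq0$, $|\G_{kk}|\leq C'/y$, $\Re w_k>0$ and $|\Im w_k|\leq Cy$. Hence
$\Re F\geq-C'$, as required.
\end{proof}

The next lemma is the main estimate. It is the only place where the ordering of the channels is used.

\begin{lemma}\label{interior}
There is a measurable function $r(q,z,t)\geq0$ such that, for all $q\in(q_0,q_1)$ and all admissible
$(z,t)$,
\begin{equation}\label{upper}
 \log|D_\pm|-\Re(t\ell_\pm)\leq r,\qquad |F-t\ell_0|\leq r,
\end{equation}
and
\begin{equation}\label{average}
 \int_{q_0}^{q_1}r(q,z,t)\,dq\leq C|t|^2\varepsilon^2y^{-10}.
\end{equation}
\end{lemma}

\begin{proof}
Since $|F-t\ell_0|\leq\|Z^{(2)}\|_1$, the claim for $F$ follows from Lemma \ref{steps}. The reflection
$x\mapsto-x$ exchanges $D_+$ and $D_-$, so it suffices to treat $D_+$ and then add the three error
terms.

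For each $j\geq0$, the function $R(\cdot,0)g$ is a square integrable solution on $x>j$. Therefore
$R(L,0)=U_{L-1}\cdots U_0\,\G$, and by (\ref{expandZ})
\begin{equation}\label{productformula}
 D_+=\det{}_P\Big(P\,U_{L-1}\cdots U_0\,(P+Z)\,e^{-i\kappa L}P\Big).
\end{equation}
The operators $U_j^0$ commute with $P$ and equal $e^{i\kappa}$ on $\ran P$. Differentiating
(\ref{productformula}) at $t=0$, we thus find
\begin{equation}\label{ellplus}
 \ell_+=\tr PZ^{(1)}+\sum_{j=0}^{L-1}\tr\big(e^{-i\kappa}PU_j^{(1)}\big).
\end{equation}
Taking $n$-th exterior powers in (\ref{productformula}) gives
\begin{equation}\label{wedge}
 \log|D_+|\leq\log\|\wedge^n(P+Z)\|
 +\sum_{j=0}^{L-1}\Big(\log\|\wedge^nU_j\|-\log|\det{}_Pe^{i\kappa}|\Big).
\end{equation}
Here $P+Z$ is regarded as a map from $\ran P$ to $\h$. From $\log\det(1+B)\leq\tr B$ we obtain
\[
 \log\|\wedge^n(P+Z)\|=\tfrac12\log\det{}_P\big((P+Z)^*(P+Z)\big)\leq\Re\tr PZ+\tfrac12\|Z\|_{\HS}^2 .
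\]

Now let $s=s(q,z)$, $X_j^0=(U_j^0)^*U_j^0$ and $X_j=U_j^*U_j$. By Lemma \ref{background}, the operator
$X_j^0$ equals $e^{-2\Im\kappa}$ on $\ran\Pi$ and is at most $e^{-2}$ on $\ker\Pi$. Lemma
\ref{channels} therefore shows that
\[
 P_q=\one_{(s,\infty)}(X_j^0).
\]
So Lemma \ref{volume} of the Appendix applies. Let $\eta_j$ be the function (\ref{eta}) for the pair
$X_j^0,X_j$. It depends on $(z,t)$ but not on $q$. We obtain
\[
\begin{split}
 \log\|\wedge^nU_j\|-\log|\det{}_Pe^{i\kappa}|
 \leq{}&\Re\tr\big(e^{-i\kappa}P(U_j-U_j^0)\big)\\
 &+\frac{\|U_j-U_j^0\|_{\HS}^2+\eta_j(s)}{2s}.
\end{split}
\]
Recall that $s\geq c$ and $\|e^{-i\kappa}P\|\leq s^{-1/2}$. By (\ref{ellplus}) and (\ref{wedge}), the
difference $\log|D_+|-\Re(t\ell_+)$ is at most a constant times
\[
 \|Z^{(2)}\|_1+\|Z\|_{\HS}^2
 +\sum_{j=0}^{L-1}\Big(\|U_j^{(2)}\|_1+\|U_j-U_j^0\|_{\HS}^2+\eta_j\big(s(q,z)\big)\Big).
\]
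By Lemma \ref{steps}, the terms not involving $\eta_j$ add up to at most $C|t|^2\varepsilon^2y^{-5}$
for every $q$. The same lemma, together with $\|U_j^0\|\leq1$ and $|t|v_j\leq1$, gives
$\|X_j-X_j^0\|_{\HS}\leq Cy^{-4}|t|v_j$. Since $\partial_qs\leq-cy$ and $\eta_j\geq0$, it follows from
(\ref{koplienko}) that
\[
 \int_{q_0}^{q_1}\eta_j\big(s(q,z)\big)\,dq\leq\frac{C}{y}\int_0^\infty\eta_j(s)\,ds
 =\frac{C}{2y}\|X_j-X_j^0\|_{\HS}^2\leq Cy^{-9}|t|^2v_j^2 .
\]
Summation over $j$ proves (\ref{average}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{sumrule}]
Put $\tau=c_0/\varepsilon$. By Lemma \ref{triangle}, $y^{-10}$ is integrable with respect to $\omega$ on
$\partial\T\setminus I$. So by (\ref{average}), Fubini's theorem and Chebyshev's inequality, we can
choose a single $q\in(q_0,q_1)$ for which
\begin{equation}\label{goodq}
 \int_{\partial\T\setminus I}r(q,z,1)\,d\omega(z)\leq C\varepsilon^2,\qquad
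 \frac1{2\pi}\int_0^{2\pi}r(q,z_0,\tau e^{i\varphi})\,d\varphi\leq C .
\end{equation}
We fix this $q$. By (\ref{linear}),
\begin{equation}\label{split}
 u=\sum_\pm\big(\log|D_\pm|-\Re\ell_\pm\big)-\Re(F-\ell_0),
\end{equation}
so (\ref{upper}) gives $u\leq3r$ on $\partial\T\setminus I$.

It remains to bound $u(z_0)$ from below. The functions $f_\pm(t)=D_\pm(z_0,t)e^{-t\ell_\pm(z_0)}$ are
holomorphic near the disc $|t|\leq\tau$, and $f_\pm(0)=1$, $f_\pm'(0)=0$. By (\ref{upper}) and
(\ref{goodq}), the mean of $\log^+|f_\pm|$ over the circle $|t|=\tau$ is at most $C$. If
$\varepsilon\leq c_0/4$, Lemma \ref{disclemma} gives $|f_\pm(1)-1|\leq C\varepsilon^2$. Hence
$\log|f_\pm(1)|\geq-C\varepsilon^2$ once $\varepsilon_0$ is small enough. Lemma \ref{steps} gives
$|F(z_0,1)-\ell_0(z_0)|\leq C\varepsilon^2$. So (\ref{split}) shows that $u(z_0)\geq-C\varepsilon^2$.
We conclude from Lemma \ref{boundary} that
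\[
 \int_I\tr(\rho-1-\log\rho)\,d\omega\leq-u(z_0)+\int_{\partial\T\setminus I}u\,d\omega
 \leq C\varepsilon^2 . \qedhere
\]
\end{proof}

The function $x-1-\log x$ is non-negative, and it exceeds $1/6$ for $0\leq x\leq1/2$. Thus
$\rho\geq1/2$ outside a set of harmonic measure at most $C\varepsilon^2$. Since $P_{q_0}\leq P_q$ and
$w\leq C$, we obtain a statement in which $q$ no longer appears. For every finite system of size
$\varepsilon\leq\varepsilon_0$ there is a set $S\subset I$ with $\omega(I\setminus S)\leq C\varepsilon^2$
such that
\begin{equation}\label{density}
 \Im\langle g,\G(\lambda+i0)g\rangle\geq c\|g\|^2
 \qquad\text{for all }\lambda\in S,\ g\in\ran P_{q_0}.
\end{equation}

\section{The absolutely continuous spectrum}

We now return to an arbitrary separable space $\h$. We use the Kuroda--Birman theorem
\cite[Theorem XI.9]{RS}: if the difference of the resolvents of two self-adjoint operators is of trace
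class, then their absolutely continuous parts are unitarily equivalent.

\begin{proof}[Proof of Theorem \ref{main}]
Let $N\geq1$ be an integer. If $n(\lambda)\geq N$, then there are a compact interval $I$ of length at
most one with $\lambda$ in its interior, and numbers $q_0<q_1<\min_I\theta$, such that
$\ran\one_{(-\infty,q_0)}(A)$ contains orthonormal vectors $g_1,\dots,g_N$. Countably many such intervals
cover the set where $n(\lambda)\geq N$. It therefore suffices to show that the multiplicity is at least
$N$ almost everywhere on one such interval $I$. We take $K=\sup_x\|V(x)\|$ and $a_-=\inf\sigma(A)-1$. We
put $\Pi=\one_{(-\infty,\Lambda)}(A)$ in the continuous model and $\Pi=1$ in the discrete model.

We first reduce to a small perturbation. Write $V=V_h+V'$ with $V_h=(1-\Pi)V(1-\Pi)$. By (\ref{hyp}),
$\int\|V'(x)\|_{\HS}^2dx<\infty$. Let $0<\varepsilon\leq\varepsilon_0$. By dominated convergence there
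are a projection $Q$ of finite rank on $\h$ and a number $M$ such that, with $J=\one_{\{|x|<M\}}Q$,
\[
 W=V'-JV'J\qquad\text{satisfies}\qquad\int_X\|W(x)\|_{\HS}^2\,dx\leq\varepsilon^2 .
\]
Let $\tilde H=H_0+V_h+W$. In the discrete model $H-\tilde H=JV'J$ has finite rank. In the continuous
model the resolvents of $H$ and $\tilde H$ map $L^2$ boundedly into $H^1(\mathbb{R};\h)$, so their
products with $J$ are Hilbert--Schmidt. In both cases the difference of the resolvents is of trace class.
Hence $H$ and $\tilde H$ have unitarily equivalent absolutely continuous parts.

Next we approximate $\tilde H$ by finite systems. Choose Borel functions $\varphi_k\geq a_-$ on
$\sigma(A)$, each taking finitely many values, such that $\varphi_k(a)\to a$ for all $a$ and
$\varphi_k(a)<q_0$ whenever $a<q_0$. In the continuous model we also require that $\varphi_k(a)<\Lambda$
if and only if $a<\Lambda$. In the discrete model we require $\varphi_k<0$. Put $A_k=\varphi_k(A)$. Take
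$g_1,\dots,g_N$ together with the first $k$ vectors of a fixed orthonormal basis of $\h$, and let $Q_k$ be
the projection onto the span of their components in the eigenspaces of $A_k$. Then $Q_k$ has finite rank,
commutes with $A_k$ and $\Pi$, and tends strongly to $1$. Let $H_{0,k}$ be the model operator for $A_k$,
and put
\[
 V_k=\one_{\{|x|<k\}}Q_k(V_h+W)Q_k,\qquad H_k=H_{0,k}+V_k .
\]
The space $L^2(X;\ran Q_k)$ reduces $H_k$, and the restriction of $H_k$ to it is a finite system of size
$\varepsilon$. The vectors $g_i$ lie in $\ran Q_k$ and in $\ran\one_{(-\infty,q_0)}(A_k)$.

Evaluation at $0$ is bounded on the form domains of all these operators. So we can define the
$N\times N$ Herglotz matrices
\[
 m_k(z)=\big(\langle g_i,\delta_0(H_k-z)^{-1}\delta_0^*g_j\rangle\big)_{i,j}
 =\int\frac{d\mu_k(\lambda)}{\lambda-z},
\]
and in the same way $m$ and $\mu$ for $\tilde H$. Apply the Fourier transform in $x$, the spectral theorem
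for $A$, and dominated convergence. This shows that $(H_{0,k}-z)^{-1}\to(H_0-z)^{-1}$ strongly, that
$(H_{0,k}-z)^{-1}\delta_0^*g_j$ converges in $L^2$, and that its value at $0$ converges in $\h$. The
operators $V_k$ are uniformly bounded and converge strongly to $V_h+W$. The Neumann series therefore
gives $m_k(z)\to m(z)$ for large $\Im z$. Herglotz functions that converge on an open set converge
locally uniformly in the upper half plane. Consequently $\mu_k\to\mu$ vaguely.

By (\ref{density}) there are sets $S_k\subset I$ with $\omega(I\setminus S_k)\leq C\varepsilon^2$ and
\[
 d\mu_k\geq c\,\one_{S_k}(\lambda)\,d\lambda\cdot\mathrm{Id}.
\]
Along a subsequence, $\one_{S_k}$ converges in the weak$^*$ topology of $L^\infty(I)$ to a function
$0\leq\chi\leq1$. Then
\[
 d\mu\geq c\,\chi(\lambda)\,d\lambda\cdot\mathrm{Id},\qquad
 \int_I(1-\chi)\,d\omega\leq C\varepsilon^2 .
\]
Now $(1+\lambda^2)^{-1}d\mu$ is the matrix spectral measure of $\tilde H$ for the $N$ vectors
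$(\tilde H-i)^{-1}\delta_0^*g_j\in L^2(X;\h)$. Its density has rank $N$ at almost every point where
$\chi>0$. So the absolutely continuous spectrum of $\tilde H$, and hence that of $H$, has multiplicity
at least $N$ on $I$ outside a set of harmonic measure at most $C\varepsilon^2$. Neither $H$ nor $C$
depends on $\varepsilon$, and $\omega$ is equivalent to Lebesgue measure on $I$. Letting
$\varepsilon\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lattice}]
We use the coordinates $x=m_1+\dots+m_d$ and $(m_2,\dots,m_d)$ on $\mathbb{Z}^d$, and we take
$\h=\ell^2(\mathbb{Z}^{d-1})$. Every edge of the lattice changes $x$ by $\pm1$, and
\[
 (H_0\psi)(x)=-B\psi(x+1)-B^*\psi(x-1),\qquad B=1+S_2+\dots+S_d,
\]
where $S_2,\dots,S_d$ are the coordinate shifts on $\h$. Under the Fourier transform, $B$ is
multiplication by $b(\xi)=1+e^{i\xi_2}+\dots+e^{i\xi_d}$, which vanishes only on a null set. Thus
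$B=|B|\Theta$ with a unitary operator $\Theta$ that commutes with $|B|$.

The unitary map $\psi(x)\mapsto\Theta^x\psi(x)$ transforms $H_0$ into the discrete model (\ref{disc})
with $A=-|B|$. It transforms $V$ into the family $\Theta^xV(x,\cdot)\Theta^{-x}$, and
\[
 \sum_x\|\Theta^xV(x,\cdot)\Theta^{-x}\|_{\HS}^2=\sum_{m\in\mathbb{Z}^d}V(m)^2<\infty .
\]
If $|\lambda|<2d$, then the open set where $|b|>|\lambda|/2$ contains $\xi=0$. As $d\geq2$, this implies
$n(\lambda)=\infty$. By Theorem \ref{main}, the absolutely continuous spectrum of $H_0+V$ has infinite
multiplicity almost everywhere on $[-2d,2d]$. Since $V$ is compact, there is no essential spectrum
outside this interval. The same statements hold for $H_0$, which is purely absolutely continuous. The
unitary equivalence follows, because an absolutely continuous operator is determined up to unitary
equivalence by its multiplicity function.
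\end{proof}

\begin{proof}[Proof of Theorem \ref{product}]
We use the continuous model with $\h=L^2(Y)$. As $V_0$ is bounded, the Trotter formula shows that the
kernel of $e^{-A}$ is bounded on the diagonal, say by $C_Y$. Since
$\one_{(-\infty,\Lambda)}(A)\leq e^{\Lambda}e^{-A}$, we have
\[
 \|V(x,\cdot)\one_{(-\infty,\Lambda)}(A)\|_{\HS}^2\leq e^{\Lambda}C_Y\int_YV(x,p)^2\,dp .
\]
So (\ref{hyp}) holds. We have $n(\lambda)\geq1$ for $\lambda>\inf\sigma(A)$, and $n(\lambda)=\infty$ for
$\lambda>\inf\sigma_{\mathrm{ess}}(A)$. Theorem \ref{main} therefore gives the asserted absolutely
continuous spectrum.

The kernel of $e^{-H_0}$ is bounded on the diagonal as well, so $Ve^{-H_0/2}$ is Hilbert--Schmidt. As $V$
is bounded, it follows that $V(H_0+i)^{-1}$ is compact. Hence
$\sigma_{\mathrm{ess}}(H_0+V)=\sigma(H_0)=[\inf\sigma(A),\infty)$, and there is no absolutely continuous
spectrum outside this half line.
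\end{proof}

\section{Outlook}

The proof uses one structural property of the model operators: the set of channels that decay most
slowly at a complex energy does not depend on that energy. This is why the cubic lattice has to be cut
along the diagonal. With layers orthogonal to a coordinate axis, the fastest channels change with the
energy in the interior of the band. The same happens for a general periodic operator in dimension
$d\geq2$, and our argument does not decide whether Killip's theorem \cite{Ki} extends to all of those.

We have also not constructed wave operators, and we make no statement about the singular part of the
spectrum. On $\mathbb{Z}^d$ the largest exponent $p$ for which all $\ell^p$ potentials preserve the
absolutely continuous spectrum is at least $2$ by Theorem \ref{lattice}. We do not determine it here.

\section{Appendix}

\subsection{Growth of exterior powers}

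Let $X^0$ and $X$ be non-negative matrices of the same size. For a convex function $f$, Klein's
inequality states that
\[
 \tr f(X)\geq\tr f(X^0)+\tr\big(f'(X^0)(X-X^0)\big),
\]
where $f'$ may be taken to be the left derivative. In particular the function
\begin{equation}\label{eta}
 \eta(s)=\tr(X-s)_+-\tr(X^0-s)_+-\tr\big(\one_{(s,\infty)}(X^0)(X-X^0)\big)
\end{equation}
is non-negative. It is Koplienko's spectral shift function \cite{Ko} of the pair. Integrating term by
term, we get
\begin{equation}\label{koplienko}
 \int_0^\infty\eta(s)\,ds=\tfrac12\tr X^2-\tfrac12\tr(X^0)^2-\tr X^0(X-X^0)
 =\tfrac12\|X-X^0\|_{\HS}^2 .
\end{equation}

\begin{lemma}\label{volume}
Let $U^0$ and $U$ be square matrices, and put $X^0=(U^0)^*U^0$ and $X=U^*U$. Let $s>0$, and suppose that
$P=\one_{(s,\infty)}(X^0)$ has rank $n$ and commutes with $U^0$. Let $U_P^{-1}$ be the inverse of $U^0$ on
$\ran P$, extended by zero. Then
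\[
 \log\|\wedge^nU\|\leq\log|\det{}_PU^0|+\Re\tr\big(U_P^{-1}(U-U^0)\big)
 +\frac{\|U-U^0\|_{\HS}^2+\eta(s)}{2s}.
\]
\end{lemma}

\begin{proof}
Let $f(x)=\log^+(x/s)$. The number $\|\wedge^nU\|^2$ is the product of the $n$ largest eigenvalues of $X$.
Hence
\[
 \log\|\wedge^nU\|^2\leq n\log s+\tr f(X),\qquad
 \log|\det{}_PU^0|^2=n\log s+\tr f(X^0).
\]
The function $h(x)=(x-s)_+/s-f(x)$ is convex, with $h'(x)=(1/s-1/x)\one_{\{x>s\}}$. Klein's inequality
for $h$ and the definition of $\eta$ give
\[
 \tr f(X)\leq\tr f(X^0)+\tr\big(P(X^0)^{-1}(X-X^0)\big)+\eta(s)/s .
\]
With $B=U-U^0$ we have $X-X^0=(U^0)^*B+B^*U^0+B^*B$. Since $P(X^0)^{-1}(U^0)^*=U_P^{-1}$ and
$0\leq P(X^0)^{-1}\leq1/s$, the middle term is at most $2\Re\tr(U_P^{-1}B)+\|B\|_{\HS}^2/s$.
\end{proof}

\subsection{Two facts from function theory}

\begin{lemma}\label{triangle}
The measure $\omega$ is equivalent to Lebesgue measure on $I$, and
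$\int_{\partial\T\setminus I}(\Im z)^{-10}d\omega<\infty$. Let $E\subset I$ be finite. Suppose that $u$ is
subharmonic in $\T$ and extends continuously, with values in $[-\infty,\infty)$, to
$\overline\T\setminus E$. If $u\leq C'+C'\sum_{e\in E}\log|z-e|^{-1}$ for some $C'$, then
$u(z_0)\leq\int_{\partial\T}u\,d\omega$.
\end{lemma}

\begin{proof}
A conformal map of $\T$ onto the disc extends analytically across the interior of each side, with
non-vanishing derivative. At an endpoint of $I$ it behaves like a twelfth power. So the part of
$\partial\T$ within distance $\delta$ of such an endpoint has harmonic measure $O(\delta^{12})$. This
proves the first two claims.

The function $u-C'\sum_e\log|z-e|^{-1}$ is subharmonic and bounded above. By the extended maximum
principle, which allows a finite exceptional set on the boundary, it is at most the Poisson integral of its
boundary values. Each function $\log|z-e|$ equals the Poisson integral of its boundary values. To see
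this, replace $e$ by $e-i\delta$ and let $\delta\downarrow0$, using monotone convergence. The last claim
follows.
\end{proof}

\begin{lemma}\label{disclemma}
Let $f$ be holomorphic near the disc $|t|\leq\tau$, where $\tau\geq4$, with $f(0)=1$ and $f'(0)=0$. If the
mean of $\log^+|f|$ over the circle $|t|=\tau$ is at most $M$, then $|f(1)-1|\leq8e^{3M}\tau^{-2}$.
\end{lemma}

\begin{proof}
The Poisson kernel is at most $3$ on $|t|\leq\tau/2$, so $|f|\leq e^{3M}$ there. The $k$-th Taylor
coefficient of $f$ is thus at most $e^{3M}(2/\tau)^k$ in modulus. Now sum over $k\geq2$.
\end{proof}

\end{document}
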